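\documentclass[amssymb,aps,nofootinbib,twocolumn]{revtex4}
\usepackage{amsmath}
\usepackage{hyperref}

\def\ket#1{| #1 \rangle}
\def\bra#1{\langle #1 |}
\def\kb#1#2{| #1 \rangle\!\langle #2 |}
\def\cN{\mathcal{N}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\E{\mathbb{E}}
\def\tr{{\rm tr}}
\def\poly{{\rm poly}}

\begin{document}

\title{Preparing ground states of quantum many-body systems at the cost of their residual entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The ground state of a local Hamiltonian on $n$ qubits can be prepared on a quantum computer, with inverse-polynomial accuracy in the energy, in a time of order $\sqrt{2^n}$. We show that, at the price of a factor $2^{o(n)}$, the dimension $2^n$ can be replaced by the number of states whose energy density is arbitrarily close to the minimum. The exponent of the running time is thus half the residual entropy, and it vanishes for systems that obey the third law of thermodynamics. This holds for spins and for fermions, on any interaction graph. The main step builds on the recent subexponential counting algorithms: it prepares the thermal state at any fixed temperature, with exponentially small error, in time $2^{o(n)}$. For all Hamiltonians of bounded degree with couplings of comparable strength, we obtain a worst-case time $2^{(1/2-c)n}$ with $c>0$.
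\end{abstract}

\maketitle

Quantum computers can follow the dynamics of a many-body system in polynomial time \cite{Llo96}, but the simulation has to start from some state, and low-energy states are expensive to make. Poulin and Wocjan \cite{PW09a} showed how to prepare the ground state of any local Hamiltonian on $n$ qubits, with an error $1/\poly(n)$ on the energy, in time $2^{n/2}\poly(n)$. This is the cost of a Grover search through the entire Hilbert space. To our knowledge, it is still the best bound at that accuracy for general Hamiltonians. We will show that the search can be confined to the bottom of the spectrum, so that $n$ is replaced in the exponent by the entropy that remains at zero temperature.

We consider Hamiltonians
\begin{equation}
H=\sum_a c_aP_a,\qquad c_a>0,\qquad M=\sum_a c_a,
\label{eq:H}
\end{equation}
where the $P_a$ are Hermitian unitaries that act on at most $k$ \emph{sites}, with $k$ fixed. For spins, the sites are the $n$ qubits and $\pm P_a$ is a Pauli string. For fermions, the sites are the $2n$ Majorana operators of $n$ modes, and $P_a$ is a product of an even number of them, times a phase. No $P_a$ is proportional to the identity or to another term, and all input numbers are rationals with $\poly(n)$ bits. Up to an additive constant, every $k$-local Hamiltonian $\sum_\alpha h_\alpha$ has this form with $M\le 2^k\sum_\alpha\|h_\alpha\|$. We assume nothing about the geometry. We write $E_0$ for the ground-state energy and $\cN(\Delta)$ for the number of eigenvalues not exceeding $E_0+\Delta$, counted with multiplicity. For ordinary matter $M$ is proportional to $n$, and an error $\epsilon M$ is an error on the energy density.

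One way to improve on Ref.~\cite{PW09a} is to start from a good trial state. If its weight on the ground space is $p$, filtering and amplification succeed after about $1/\sqrt p$ rounds \cite{GTC19,LT20}, and this is optimal for black-box methods \cite{SdW26,CGWZ26}. A cold thermal state is an obvious candidate \cite{Dal23}, but it is hard to obtain. The general method of Ref.~\cite{PW09b} takes exponential time, and the general-purpose samplers known to be efficient require a high temperature \cite{BLMT24}.

Another way is to tolerate an extensive error $\epsilon M$. Buhrman \emph{et al.} \cite{BGL25} showed that the exponent then drops below $n/2$. Following Ref.~\cite{MLT26}, Gharibian \emph{et al.} \cite{GLMT26} reduced it to $\frac n2[1-\frac35h_2(\epsilon/6k)]$, where $h_2$ is the binary entropy. These gains disappear at inverse-polynomial accuracy.

The classical side of the problem changed in October 2026, when two preprints gave algorithms that count the solutions of a $k$-SAT formula in time $2^{o(n)}$ \cite{OAI26,Ant26}. Gaspers \cite{Gas26} extended them to weighted sums. As a result, tensor networks of linear size, including shallow quantum circuits, can be contracted in subexponential time \cite{Gas26,MLY26}. The work closest to ours is Ref.~\cite{Eq26}, which contracts random products of local filters. It obtains classical algorithms for $k$-local Hamiltonians that estimate $E_0$ to within $\epsilon M$ in time $2^{o(n)}$, and that also approximate partition functions and thermal states. We use the same kind of representation. Our additions are the exponentially accurate preparation of thermal states, the treatment of fermions, and the resulting bounds at inverse-polynomial accuracy. Gaspers's theorem, stated in Appendix~\ref{ring}, is the only one of these recent results that our algorithms use. It appears in a preprint, which reports a formal verification in Lean.

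To describe the method, associate to a matrix $F$ the vector $\ket F=\sum_{xy}F_{xy}\ket x\ket y$, whose length is the Frobenius norm $\|F\|_2$. The thermal state is purified by
\begin{equation}
\ket\beta=\ket{e^{-\beta H/2}}/\sqrt Z,\qquad Z=\tr\,e^{-\beta H}.
\end{equation}
Fix a small step $\tau$, draw a number $L$ from the Poisson distribution of mean $\lambda=\beta M/2\tau$, and draw terms $a_1,\dots,a_L$ independently with probabilities $c_a/M$. The random product
\begin{equation}
W=(I-\tau P_{a_1})\cdots(I-\tau P_{a_L})
\label{eq:W}
\end{equation}
has mean exactly $e^{-\beta H/2}$. Similar products are used to simulate real-time evolution \cite{Cam19,GD24}. When $\beta M=O(n)$, $\tau$ is constant and the particles are spins, $W$ is a tensor network of linear size. Its entries and the marginals of $\ket W$ can then be computed in time $2^{o(n)}$. A quantum computer can use these numbers to build $\ket W$ one qubit at a time \cite{Zal98,GR02}.

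The natural plan is to sample $S$ such products and prepare their average. This falls short in two ways. The error decreases only as $S^{-1/2}$, so it cannot be made exponentially small in subexponential time, whereas the ground-state amplitude that we intend to amplify may itself be exponentially small. Moreover, for fermions the network is too large. The standard mapping to qubits with the least overhead gives terms of weight $\log n$ \cite{BK02}, while the counting algorithms save only a factor $\sqrt{\log n}$ in the exponent. We therefore make two changes.

The first is to average over all the products at once, as a linear combination of states \cite{CW12}. The cost of doing so is the ratio between the largest norm $\|W\|_2$ in the combination and the norm $\sqrt Z$ of the result. In the worst case this ratio is exponential. However, we prove in Appendix~\ref{moments} that
\begin{equation}
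\E\,\|W\|_2^{2j}\le Z^j\,e^{2j^2\tau\beta M}
\label{eq:moment}
\end{equation}
for every positive integer $j\le1/2\tau$. The point is that the bound is relative to the true partition function, at every temperature. If $\tau$ tends slowly to zero, we can discard all products whose norm exceeds $\sqrt Z$ by more than a factor $2^{o(n)}$, and the average changes by only an exponentially small amount.

The second change is to keep the fermionic signs out of the local terms. The sign acquired by sorting a word of $v$ Majorana operators counts the inversions of a permutation. We cut both the original order and the sorted order into about $v^{1/3}$ intervals, which places the letters on a grid. Inversions within a row or a column involve only about $v^{2/3}$ letters. The remaining ones depend only on the parities of the cells, as is familiar for crossing lines in fermionic tensor networks \cite{COBV10}. The sign is thus a product of factors that each read $O(v^{2/3})$ bits and together read $O(v)$. Gaspers's theorem evaluates such sums as quickly as local ones (Appendix~\ref{ring}).

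Together these give our first result, proved in Appendix~\ref{thermal}. \emph{Let $\beta>0$, $0<\eta\le\frac12$, and $w=n+\beta M+\ln(1/\eta)$. A randomized classical algorithm outputs, with probability at least $1-\eta$, a quantum circuit that prepares $\ket\beta$ to within distance $\eta$. The running time and the size of the circuit are at most}
\begin{equation}
T=2^{O(w/(\log w)^{1/6})}.
\label{eq:T}
\end{equation}
Logarithms written $\log$ are binary, and implied constants depend only on $k$. In particular, if $\beta M=O(n)$ and $\eta=2^{-O(n)}$, then $T=2^{o(n)}$. Phase transitions and glassiness play no role.

We now use this state, at $\beta=n/\epsilon M$, as a trial state. At least half of its weight lies within $\epsilon M$ of $E_0$, and inside that band the lower levels are the more populated. Filtering and amplification then give our main result, proved in Appendix~\ref{ground}. \emph{Let $0<\epsilon\le1$ and $0<\delta\le\epsilon M$, and suppose we are given a number $r\ge\cN(\epsilon M)/\cN(\delta)$. In time}
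\begin{equation}
\sqrt r\;\,2^{O\left(n/[\epsilon(\log n)^{1/6}]\right)}\;\poly(M/\delta)
\label{eq:main}
\end{equation}
\emph{a quantum computer prepares a state whose energy, if measured, is below $E_0+3\delta$ with probability at least $1-2^{-n}$.} It also returns $E_0$ to within $2\delta$. If the spectral gap is at least $3\delta$, the output lies in the ground space with the same probability. The choice $r=2^n$ is always allowed and reproduces the exponent of Ref.~\cite{PW09a}. As in that work, the filter can also be centered on an energy inside the spectrum.

To see what Eq.~(\ref{eq:main}) means physically, define the residual entropy per particle of a family of Hamiltonians by
\begin{equation}
s_0=\lim_{\epsilon\to0}\ \limsup_{n\to\infty}\ \frac1n\log\cN(\epsilon M).
\end{equation}
For any $s>s_0$ there is a fixed $\epsilon$ for which $r=2^{sn}$ is valid at large $n$. The ground state can therefore be prepared in time
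\begin{equation}
2^{sn/2+o(n)}\qquad\text{for every }s>s_0,
\label{eq:s0}
\end{equation}
to accuracy $1/\poly(n)$ and even to accuracy $2^{-o(n)}M$. The third law, in the form $s_0=0$, gives a time below $2^{cn}$ for every $c>0$. No spectral gap is needed.

Three cases require no assumption on the spectrum (see Appendix~\ref{families} for the last two). First, at extensive accuracy we can take $\delta=\epsilon M$ and $r=1$. The time is $2^{o(n)}$ for every Hamiltonian of the form (\ref{eq:H}), compared with nearly $2^{n/2}$ in Ref.~\cite{GLMT26}. For spins, this is the state-preparation counterpart of the energy estimate in Ref.~\cite{Eq26}.

Second, take an arbitrary classical spin model in independent random fields of unit strength. Add an arbitrary quantum perturbation of norm at most $gn$, such as a transverse field, with $M=O(n)$ in total. For small $g$, with probability at least $0.9$ over the fields, the time at inverse-polynomial accuracy is $2^{O(n\sqrt g\log(1/g))}$.

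Third, the exponent improves in the worst case. Order the sites in any way, let $M_i$ be the total strength of the terms whose last site is $i$, and put $V=\sum_iM_i^2$. Given any $0<\theta\le|E_0|$, accuracy $\delta$ is reached in time
\begin{equation}
2^{n/2+o(n)}\,e^{-\theta^2/4V}\,\poly(M/\delta).
\label{eq:worst}
\end{equation}
Suppose that each site belongs to between $1$ and $D$ terms and that the couplings differ by at most a factor $\kappa$. At inverse-polynomial accuracy, Eq.~(\ref{eq:worst}) then gives $2^{(1/2-c)n}$ with $c=\Omega(1/\kappa D^3)$, however frustrated the system is. For the frustration-free problem, quantum SAT, the role of evenly distributed interactions is studied in Ref.~\cite{HKLT26}.

We do not lower the exponent for every local Hamiltonian, and there is a known obstacle to doing so. Chia \emph{et al.} \cite{CHLS26} encode a verification circuit in a local Hamiltonian with almost no extra qubits. Padding their construction shows that the exponent in Eq.~(\ref{eq:s0}) cannot be lowered, at any positive value of the residual entropy, without beating Grover's algorithm on general circuits with a small workspace (Appendix~\ref{families}). The new counting algorithms do not do this, since they apply only to circuits of barely superlinear size.

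There are two further limitations. Our energy scale is $M$ rather than $\|H\|$, so we gain nothing for dense models with $M\gg\|H\|$, such as the Sherrington--Kirkpatrick model. The bounds are also purely asymptotic, because the counting algorithms overtake brute force only at astronomical sizes \cite{DL26}.

In conclusion, cooling a system of spins or fermions to any fixed temperature takes subexponential time on a quantum computer. The exponential cost of preparing a ground state comes entirely from the states that survive this cooling, and it is at most the square root of their number.

\appendix

\section{Gaspers's result and fermionic traces}
\label{ring}

A \emph{constraint} is a function of some bits with values in a commutative ring, and its \emph{width} is the number of bits it reads. We use Theorem 27 of Ref.~\cite{Gas26}. Suppose that the widths of a family of constraints are at most $B$ and add up to $\Lambda$. Then the sum, over all assignments of the bits they read, of the product of the constraints can be computed deterministically with
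\begin{equation}
2^{O\left(\Lambda/\sqrt{\log(2+\Lambda/B)}\right)}
\label{eq:gaspers}
\end{equation}
operations. A ring operation and an evaluation of a constraint each count as one operation.

Call \emph{generators} the single-qubit Pauli matrices in the case of spins, and the Majorana operators $\gamma_1,\dots,\gamma_{2n}$ in the case of fermions. Let each $G_t$ be a nonempty product of at most $\max(k,2)$ generators, with $v\ge2$ generators in all. Let $\alpha_t$ and $\alpha'_t$ be complex rationals with $\poly(v,n)$ bits. We claim that
\begin{equation}
\tr\prod_t(\alpha_tI+\alpha'_tG_t)
\label{eq:trace}
\end{equation}
can be computed exactly in time $2^{O(v/\sqrt{\log v})}\poly(n)$.

After clearing denominators, the answer is a Gaussian integer with $\poly(v,n)$ bits. We may therefore work in $\mathbb Z[i]$ modulo a power of two that has polynomially many bits, where each operation takes polynomial time. For spins, we assign a bit to each segment of a qubit line between two consecutive factors acting on it. Each factor is then a constraint of bounded width, and Eq.~(\ref{eq:gaspers}) applies with $\Lambda=O(v)$ and $B=O(1)$.

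For fermions, number the $v$ letters in order of appearance, and let letter $p$ be $\gamma_{\mu(p)}$. Let the bit $x_p$ record whether this letter is present in a given term of the expansion of Eq.~(\ref{eq:trace}). Factor $t$ becomes a constraint on its own letters. It equals $\alpha_t$ if all are absent, $\alpha'_t$ if all are present, and $0$ otherwise.

Let $\pi(p)$ be the position of letter $p$ after sorting by $\mu(p)$, with equal letters kept in their original order. The anticommutation relations give
\begin{equation}
\tr\prod_p\gamma_{\mu(p)}^{x_p}=2^n(-1)^{J(x)},\quad
J(x)=\!\!\sum_{\substack{p<p'\\ \pi(p)>\pi(p')}}\!\!x_px_{p'},
\end{equation}
if every Majorana operator is present an even number of times. Otherwise the trace is zero. We impose the evenness condition by attaching to each letter a bit that holds the running parity of its Majorana operator. These bits are determined by $x$, and they require $v$ constraints of width at most $3$.

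It remains to produce the sign. Put $b=\lceil v^{2/3}\rceil$ and $K=\lceil v/b\rceil$. Place letter $p$ in row $\lceil p/b\rceil$ and column $\lceil\pi(p)/b\rceil$ of a $K\times K$ grid, and let $z_{ij}$ be the parity of the $x_p$ in cell $(i,j)$. The pairs counted by $J$ are of three kinds: those in the same row, those in the same column but different rows, and those in different rows and columns. Two letters in cells $(i,j)$ and $(i',j')$, with $i<i'$ and $j\ne j'$, are inverted exactly when $j>j'$. Hence the third kind contributes
\begin{equation}
\sum_{i<i',\ j>j'}z_{ij}z_{i'j'}\pmod 2.
\label{eq:cells}
\end{equation}

Now introduce the $z_{ij}$ as new bits. For each row, one constraint of width at most $b+K$ vanishes unless the $z_{ij}$ of that row are correct, and otherwise supplies the sign of the pairs of the first kind in that row. For each column, one constraint of width at most $b$ supplies the sign of its pairs of the second kind. A last constraint, of width $K^2$, supplies the sign from Eq.~(\ref{eq:cells}). Altogether $\Lambda=\Theta(v)$ and $B=O(v^{2/3})$, so $\log(2+\Lambda/B)=\Omega(\log v)$. This proves the claim.

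\section{Moments of the random product}
\label{moments}

If $Y_{a_1},Y_{a_2},\dots$ are independent, identically distributed matrices and $L$ is an independent Poisson variable of mean $\lambda$, then
\begin{equation}
\E\,[Y_{a_1}\cdots Y_{a_L}]=\exp[\lambda(\E Y_a-I)].
\label{eq:poisson}
\end{equation}
Taking $Y_a=I-\tau P_a$ gives $\E W=A$, where $A=e^{-\beta H/2}$ and $\|A\|_2^2=Z$.

To prove Eq.~(\ref{eq:moment}), let $\ket I=\sum_x\ket x\ket x$ and write
\begin{equation}
\|W\|_2^{2j}=\bra I^{\otimes j}(W\otimes\overline W)^{\otimes j}\ket I^{\otimes j},
\end{equation}
where the bar denotes complex conjugation. Let $P_a^{(l)}$ and $H^{(l)}$ act on the $l$th of these $2j$ tensor factors, conjugated when $l$ is even. Apply Eq.~(\ref{eq:poisson}) to $Y_a=\prod_l(I-\tau P_a^{(l)})$. This gives $\E(W\otimes\overline W)^{\otimes j}=e^{\cA+\cB}$, with
\begin{align}
\cA&=-\frac\beta2\sum_lH^{(l)},\\
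\cB&=\lambda\sum_a\frac{c_a}M\sum_{\substack{Q\subseteq\{1,\dots,2j\}\\ |Q|\ge2}}(-\tau)^{|Q|}\prod_{l\in Q}P_a^{(l)}.
\end{align}
Thus $\cB$ is a linear combination of tensor products of unitaries. The moduli of its coefficients add up to
\begin{equation}
\chi=\lambda[(1+\tau)^{2j}-1-2j\tau]\le\lambda(2j\tau)^2=2j^2\tau\beta M,
\end{equation}
because $e^y-1-y\le y^2$ for $0\le y\le1$.

Next, use the Dyson series
\begin{equation}
e^{\cA+\cB}=\sum_{m\ge0}\int e^{t_0\cA}\cB e^{t_1\cA}\cdots\cB e^{t_m\cA}\,dt.
\end{equation}
The integral runs over the simplex $t_i\ge0$, $\sum_it_i=1$, which has volume $1/m!$. When each $\cB$ is expanded, every term becomes a tensor product of $2j$ matrices. Up to conjugation, each of them has the form
\begin{equation}
F=A^{t_0}U_1A^{t_1}\cdots U_mA^{t_m}
\end{equation}
with unitary $U_i$. H\"older's inequality for Schatten norms gives
\begin{equation}
\|F\|_2\le\prod_i\|A^{t_i}\|_{2/t_i}=\prod_iZ^{t_i/2}=\sqrt Z.
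\end{equation}
For any two such matrices, $|\bra IF\otimes F'\ket I|\le\|F\|_2\|F'\|_2\le Z$. The terms of order $m$ therefore contribute at most $Z^j\chi^m/m!$, and summing over $m$ gives Eq.~(\ref{eq:moment}).

\section{Detailed analysis for the thermal state problem}
\label{thermal}

Assume $n\ge2$, and choose
\begin{gather}
q=1+\lceil(\log w)^{1/6}\rceil,\qquad\tau=1/q^2,\nonumber\\
u=6w/q,\qquad L_0=\lceil5wq^2\rceil.
\end{gather}
Since $q\ge2$, Eq.~(\ref{eq:moment}) holds for $j=1$ and $j=q$:
\begin{equation}
\E\|W\|_2^2\le Ze^{2w/q^2},\qquad\E\|W\|_2^{2q}\le Z^qe^{2w}.
\label{eq:two}
\end{equation}
By Markov's inequality, $\Pr[\|W\|_2>e^u\sqrt Z]\le e^{2w-2qu}=e^{-10w}$. Also $\Pr[L>L_0]\le2^{-L_0}\E2^L=2^{-L_0}e^\lambda\le e^{-10w}$, because $\lambda\le wq^2/2$. Call a product \emph{atypical} if either event occurs. This has probability at most $2e^{-10w}$.

We first show how to prepare a single product with $L\le L_0$. The weight that $\ket W$ puts on the basis states with a given prefix is $\tr(\Pi W\Pi'W^\dagger)$, where $\Pi$ and $\Pi'$ are products of projectors $(I\pm\sigma^z_i)/2$. The empty prefix gives $\|W\|_2^2$. An entry of $W$ is $W_{xy}=\tr(W\kb yx)$. Here $\kb yx$ equals $\kb xx$ multiplied on the left by $\sigma^x_i$ at each position where $x$ and $y$ differ.

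For fermions we use the Jordan--Wigner basis. There $\sigma^z_i=-i\gamma_{2i-1}\gamma_{2i}$, and $\gamma_{2i-1}$ flips bit $i$ up to a known sign. In both cases, all these numbers are traces of the form (\ref{eq:trace}) with $v=O(wq^2)$. Each can be computed in time
\begin{equation}
T_1=2^{O(wq^2/\sqrt{\log w})}.
\end{equation}
Turning this computation into a reversible circuit changes only the constant in the exponent.

The state is now built in the standard way \cite{Zal98,GR02}. For each of the $2n$ qubits in turn, we compute the weights of the two extensions of the current prefix, rotate the qubit accordingly, and uncompute. We then compute, imprint, and uncompute the phase of $W_{xy}$. This yields $\ket W/\|W\|_2$, including its overall phase. The procedure can be controlled on a register that holds the \emph{history} $\omega=(L,a_1,a_2,\dots)$.

Next we need a rough value of $Z$. Sample $S=\lceil4we^{2w/q^2}\rceil$ products classically, abort if one has $L>L_0$, and let $z$ be the largest of their norms. Since $\E\|W\|_2\ge\|A\|_2=\sqrt Z$, the Paley--Zygmund inequality and Eq.~(\ref{eq:two}) give
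\begin{equation}
\Pr\big[\|W\|_2\ge\tfrac12\sqrt Z\big]\ge\tfrac14e^{-2w/q^2}.
\end{equation}
So $z\ge\frac12\sqrt Z$ except with probability $e^{-w}$. The probability that some sample is atypical is at most $2Se^{-10w}\le e^{-w}$. The total failure probability is at most $2e^{-w}\le2\eta/e$, which leaves room for rounding errors in the sampling. Let $R$ be a power of two between $2ze^u$ and $4ze^u$. Barring failure,
\begin{equation}
e^u\sqrt Z\le R\le4e^{2u}\sqrt Z.
\label{eq:R}
\end{equation}

We \emph{keep} a history if $L\le L_0$ and $\|W\|_2\le R$, and define $\widetilde W=\E[W\,\mathbf 1_{\rm kept}]$. Only atypical histories are discarded. By the Cauchy--Schwarz inequality and Eq.~(\ref{eq:two}),
\begin{equation}
\|\widetilde W-A\|_2\le\sqrt{Ze^{w/2}\cdot2e^{-10w}}\le e^{-4w}\sqrt Z.
\label{eq:bias}
\end{equation}

The quantum circuit starts by preparing $\sum_\omega\sqrt{\Pr(\omega)}\ket\omega$. This is a product of one register for $L$, with all values above $L_0$ merged, and $L_0$ registers for the indices, of which the first $L$ are used. Controlled on $\omega$, the circuit computes whether the history is kept. If so, it prepares $\ket W/\|W\|_2$ and rotates a flag qubit so that $\ket1$ has amplitude $\|W\|_2/R$. Finally, it erases its workspace and undoes the preparation of the history register.

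The component with that register in $\ket0$ and the flag in $\ket1$ is exactly $\ket{\widetilde W}/R$. By Eqs.~(\ref{eq:R}) and (\ref{eq:bias}), its norm is at least $e^{-2u}/8$. Fixed-point amplitude amplification \cite{YLC14} takes a component of norm at least $\alpha$ to within distance $\xi$ of its normalized version, up to a phase, in $O(\alpha^{-1}\log(1/\xi))$ rounds. With $\xi=e^{-4w}$, we need $O(we^{2u})$ rounds.

Equation~(\ref{eq:bias}) puts the normalized $\ket{\widetilde W}$ within $2e^{-4w}$ of $\ket\beta$. Carrying out all rotations to $\poly(w)$ digits adds an error of at most $e^{-4w}$. The total error, auxiliary qubits included, is $4e^{-4w}\le\eta$. The cost is
\begin{equation}
(S+e^{2u})\,T_1\,\poly(w)=2^{O(w/q+wq^2/\sqrt{\log w})},
\end{equation}
which is Eq.~(\ref{eq:T}).

\section{Detailed analysis for the ground state problem}
\label{ground}

Let $p_\Delta$ be the thermal weight of the energies up to $E_0+\Delta$. Suppose first that we know a number $p\ge2^{-n-1}$ with $p_\delta\ge p$, where $\delta\le M$. We show that the required state can be prepared in time
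\begin{equation}
p^{-1/2}\,T\,\poly(n,M/\delta),
\label{eq:filter}
\end{equation}
where $T$ is given by Eq.~(\ref{eq:T}) with $\eta=2^{-n-3}$. The argument is the usual filtering one \cite{PW09a,LT20}. The circuit of Appendix~\ref{thermal} prepares a state $\psi$ whose component at energies up to $E_0+\delta$ has norm at least $\sqrt p-\eta\ge\sqrt p/2$.

Given a threshold $E$ and $\xi>0$, there is a circuit of size $\poly(n,M/\delta,\log(1/\xi))$ that applies an operator $f(H)$ when a flag is raised \cite{GSLW19,LT20}. On the spectrum of $H$, the function $f$ satisfies $|f|\le1$ everywhere, $f\ge\frac12$ up to $E$, and $|f|\le\xi$ from $E+\delta$ on. We try the thresholds $E=-M,-M+\delta,\dots$ in increasing order. Since $E_0\le0$, at most $M/\delta+3$ of them are needed. For each, we apply the filter to a fresh copy of $\psi$, run $t$ rounds of fixed-point amplification, and measure the flag. We stop at the first success.

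Let $E^*$ be the first threshold that is at least $E_0+\delta$, so that $E^*<E_0+2\delta$. At $E^*$ the flagged component has norm at least $\sqrt p/4$. Hence $t=O(n/\sqrt p)$ rounds make the failure probability there at most $2^{-n-2}$.

At every threshold, the flagged component remains a multiple of $f(H)\psi$ throughout the amplification. The multiplier has modulus at most $2t+1$, because each generalized reflection about the initial state adds at most $2$ to it. So the probability of succeeding with an energy of $E+\delta$ or more is at most $(2t+1)^2\xi^2$. Choosing $\log(1/\xi)=O(n+\log(M/\delta))$ makes the sum of these probabilities at most $2^{-n-2}$.

Including the failure of the classical stage, the total error probability is below $2^{-n}$. Outside these events, the output has energy below $E^*+\delta<E_0+3\delta$. The successful threshold then lies between $E_0-\delta$ and $E_0+2\delta$. This proves Eq.~(\ref{eq:filter}).

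Now take $\beta=n/\epsilon M$. The levels above $E_0+\epsilon M$ contribute at most $2^ne^{-n}e^{-\beta E_0}$ to $Z$. This is less than the contribution of a single ground state, so $p_{\epsilon M}\ge\frac12$. Boltzmann weights decrease with the energy, and therefore
\begin{equation}
p_\delta\ge\frac{\cN(\delta)}{\cN(\epsilon M)}\,p_{\epsilon M}\ge\frac1{2r}.
\label{eq:ratio}
\end{equation}
We may assume $r\le2^n$. Since $w=O(n/\epsilon)$, Eq.~(\ref{eq:filter}) gives Eq.~(\ref{eq:main}).

If no bound $r$ is known, one can double it repeatedly and retain the output with the lowest threshold. The retained state is then correct, with high probability, from the time (\ref{eq:main}) onward. The algorithm cannot tell when that time has been reached.

Finally, suppose we want an energy near some $\mu$ with $|\mu|\le M$. Assume that $\delta\le\epsilon M/2$ and that some eigenvalue lies within $\delta$ of $\mu$. Up to a constant, $(H-\mu)^2/M$ has the form (\ref{eq:H}), with terms on at most $2k$ sites and total strength at most $4M$. We prepare its thermal state at $\beta=2n/\epsilon^2M$.

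The eigenvalues of $H$ farther than $\epsilon M$ from $\mu$ have total Boltzmann weight at most $2^ne^{-2n}$. Each one within $\delta$ has weight at least $e^{-n/2}$. So Eq.~(\ref{eq:ratio}) still holds, with $\cN(\Delta)$ now counting the eigenvalues within $\Delta$ of $\mu$. A product of two filters, one on each side, then gives an energy within $2\delta$ of $\mu$. The time is given by Eq.~(\ref{eq:main}), with $\epsilon^2$ in place of $\epsilon$ in the exponent.

\section{Detailed analysis for specific families}
\label{families}

We begin with the disordered systems. Let $H=H'+H''$, where $H'$ is a diagonal Hamiltonian plus $\sum_ih_i\sigma^z_i$, and the $h_i$ are independent and uniform on $[-1,1]$. Assume $\|H''\|\le gn$ with $0<g\le1/100$, and $M=O(n)$. Rounding errors in the fields can be absorbed in $H''$.

We use a standard argument for random-field models (cf.\ Ref.~\cite{AW90}). In the thermal state of $H'$ at inverse temperature $b=g^{-1/2}$, the magnetization of spin $i$ obeys $\partial m_i/\partial h_i=-b(1-m_i^2)$. Integrating over $h_i$ gives $\E(1-m_i^2)\le1/b$. The less likely value of this spin has probability $(1-|m_i|)/2\le(1-m_i^2)/2$. By Markov's inequality, with probability at least $0.9$ over the fields, the average of these probabilities over $i$ is at most $5/b$. Subadditivity and concavity then bound the entropy, in bits, by $\Sigma=nh_2(5/b)$.

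It follows that $\tr\,e^{-bH'}\le2^\Sigma e^{-bE_0'}$, where $E'_0$ is the ground-state energy of $H'$. Thus $H'$ has at most $2^\Sigma e^{b\Delta}$ levels within $\Delta$ of $E_0'$. By Weyl's inequality, adding $H''$ moves each level by at most $gn$. We therefore take $\Delta=\epsilon M+2gn$. For a small enough constant $\epsilon$, this gives
\begin{equation}
\log\cN(\epsilon M)\le n\,[h_2(5\sqrt g)+3\sqrt g],
\end{equation}
and Eq.~(\ref{eq:main}) yields the stated time.

We turn to Eq.~(\ref{eq:worst}). It rests on a Gaussian bound for $Z$ of the kind proved in Ref.~\cite{DMTL21}. Let $H_i$ collect the terms whose last site is $i$, so that $\|H_i\|\le M_i$, and let $H_{<i}=\sum_{j<i}H_j$. For $M_i>0$, convexity of the exponential gives
\begin{equation}
e^{-\beta H_i}\le\cosh(\beta M_i)\,I-\sinh(\beta M_i)\,H_i/M_i.
\end{equation}
Moreover $\tr(e^{-\beta H_{<i}}H_i)=0$, because every term of $H_i$ involves site $i$ and the exponential does not. The Golden--Thompson inequality then yields
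\begin{equation}
\tr\,e^{-\beta(H_{<i}+H_i)}\le\cosh(\beta M_i)\,\tr\,e^{-\beta H_{<i}}.
\end{equation}
By induction, $Z\le2^ne^{\beta^2V/2}$. At $\beta=\theta/V$, the ground state has thermal weight
\begin{equation}
e^{-\beta E_0}/Z\ge2^{-n}e^{\theta^2/2V}.
\end{equation}
There are at most $2n$ sites, so $\beta M\le M^2/V\le2n$ by the Cauchy--Schwarz inequality. Hence $T=2^{o(n)}$, and Eq.~(\ref{eq:filter}) gives Eq.~(\ref{eq:worst}).

When each site belongs to at most $D$ terms, we can take $\theta=M/(4^{k+1}D)$; see Ref.~\cite{HM17} for bounds of this type. To prove this, mark each term independently with probability $y=1/(4^kD)$. Let $Q$ be the set of marked terms that share no site with another marked term. These terms commute, and
\begin{equation}
\rho=2^{-n}\prod_{a\in Q}(I-P_a)
\end{equation}
is a state.

If $a\in Q$, which has probability at least $y(1-kDy)$, then $\tr(\rho P_a)=-1$. Otherwise $\tr(\rho P_a)=0$, unless $\pm P_a$ is a product of two or more terms of $Q$. Such factors are restrictions of $P_a$ to subsets of its sites, so there are at most $2^k$ candidates. Two of them are marked with probability at most $4^ky^2/2$. Therefore
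\begin{equation}
E_0\le\E\,\tr(\rho H)\le-My\Big(1-\frac k{4^k}-\frac1{2D}\Big)\le-\frac{My}4.
\end{equation}
If all couplings lie in $[c_0,\kappa c_0]$ and every site belongs to some term, then $V\le\kappa c_0DM$ and $M\ge c_0n/k$. Consequently
\begin{equation}
\frac{\theta^2}{4V}\ge\frac{n}{4^{2k+3}\,k\,\kappa D^3},
\end{equation}
as claimed.

It remains to justify the remark on optimality. Theorem 1.1 of Ref.~\cite{CHLS26} maps a verification circuit with $G$ gates on $N$ qubits to a $k$-local Hamiltonian $H_C$ on $n'=N+O(G^{1/(k-1)})$ qubits. This Hamiltonian has polynomial norm, and its ground-state energy, to constant accuracy, determines whether the circuit accepts some witness. Consider classical reversible circuits with $\nu$ inputs, $o(\nu)$ auxiliary bits, and $o(\nu^{k-1})$ gates, where $k\ge3$. For these, $n'=\nu+o(\nu)$.

Fix $0<s\le1$ and let $n=\lceil n'/s\rceil$. With $M_C$ the total strength of $H_C$, set
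\begin{equation}
H=H_C+\frac{M_C}n\sum_{i=n'+1}^n\sigma^z_i.
\end{equation}
Then $M\le2M_C$. A level within $\epsilon M$ of $E_0$ has at most $\epsilon n$ of the added spins flipped. So $\cN(\epsilon M)\le2^{n'+nh_2(\epsilon)}$ for $\epsilon\le\frac12$, and $s_0\le s$.

Now suppose that some algorithm found $E_0$ to inverse-polynomial accuracy in time $2^{(s/2-c)n}$, with $c>0$, for all $k$-local families with $s_0\le s$. It would decide the satisfiability of these circuits in time $2^{(1/2-c/s)\nu+o(\nu)}$, exponentially faster than Grover's algorithm.

\end{document}
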